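\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mF}{\mathbb F}
\newcommand{\mE}{\mathbb E}
\newcommand{\mC}{\mathbb C}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\mP}{\mathbb P}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sdim}{sdim}
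\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Des}{Des}
\DeclareMathOperator{\maj}{maj}
\DeclareMathOperator{\ord}{ord}

\title[The M\"obius function and polynomials of large degree]{Orthogonality of the M\"obius function to polynomials of large degree, with applications to polynomial equations in primes over $\mF_q[x]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For odd $q$, we show that the M\"obius function on the elements of $\mF_q[x]$ of degree less than $n$ has correlation $O(\exp(-c(n/(m^2\log n))^{1/3}))$ with every polynomial phase of degree $m$. The constants are absolute, so $m$ may exceed the characteristic and may grow almost as fast as $\sqrt n$. We give applications to prime solutions of an equation of large degree, to M\"obius sums over arbitrary varieties, and to bounded depth circuits.
\end{abstract}

\maketitle
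\tableofcontents

\section{Introduction}\label{intro}

Let $q$ be a power of a prime $p$. The M\"obius function of $\mF_q[x]$ is
\[
\mu(g)=\begin{cases}
(-1)^j & \text{if $g$ is a unit times a product of $j$ distinct monic irreducibles},\\
0 & \text{otherwise}.
\end{cases}
\]
Write $G_n$ for the set of $g\in\mF_q[x]$ of degree less than $n$, and $A_n$ for the set of monic $g$ of degree $n$. A \emph{polynomial} on either set means a polynomial in the coefficients $g_0,\dots,g_{n-1}$ of $g$. We prove the following estimate.

\begin{theorem}[Orthogonality to polynomials of large degree]\label{main}
There are absolute constants $c,C>0$ with the following property. Let $q$ be odd, $n\ge2$ and $m\ge1$. Let $P:G_n\to\mF_q$ be a polynomial of degree at most $m$, and let $F:\mF_q\to\mC$ satisfy $|F|\le1$ (for instance, $F$ may be a character). Then
\[
|\mE_{g\in G_n}\mu(g)F(P(g))|\le C\exp\Big(-c\Big(\frac{n}{m^2\log n}\Big)^{1/3}\Big).
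\]
The same holds with $A_n$ in place of $G_n$.
\end{theorem}

For $m=o(\sqrt n/\log^2n)$ the saving beats every power of $n$. This allows us to pass from $\mu$ to the von Mangoldt function $\Lambda$. Put
\[
\Lambda_N(g)=-\sum_{\substack{u\mid g,\ u\text{ monic}\\ \deg u\le N}}\mu(u)\deg u .
\]

\begin{theorem}[Polynomial equations in primes]\label{primes}
Let $q$ be odd, let $m\ge1$ and $2\le N\le n$, and let $P:A_n\to\mF_q$ be a polynomial of degree at most $m$. Put $\delta=n^2\exp(-c(N/(m^2\log n))^{1/3})$, for a suitable absolute constant $c>0$.
\begin{enumerate}
\item If $|F|\le1$, then $\mE_{g\in A_n}(\Lambda(g)-\Lambda_N(g))F(P(g))=O(\delta)$.
\item Suppose that $|\mE_{g\in A_n}\chi(P(g)+l(g))|\le q^{-2N}$ for every non-trivial additive character $\chi$ and every polynomial $l$ of degree at most $1$. Then for every $a\in\mF_q$,
\[
\sum_{g\in A_n,\ P(g)=a}\Lambda(g)=q^{n-1}+O(\delta q^n).
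\]
\end{enumerate}
\end{theorem}

For example, let $s=\lfloor n/2\rfloor$ and $P(g)=\sum_{i<s}g_ig_{s+i}+P_1(g_s,\dots,g_{n-1})$. Averaging first over $g_0,\dots,g_{s-1}$ shows that (2) applies with $N=\lfloor n/4\rfloor$. So for fixed odd $q$, the polynomial $P$ is equidistributed on the primes for every choice of $P_1$ of degree $o(\sqrt n/\log^2n)$.

Linear phases were treated by Porritt \cite{Por} and by Bienvenu and L\^e \cite{BL}, who also treated quadratic phases. Meilin \cite{Mei} proved that for each $m$ there is $t_m\in(0,1)$ such that
\begin{equation}\label{meilin}
|\mE_{g\in G_n}\mu(g)\chi(P(g))|\le q^{-n^{t_m}}
\end{equation}
when $\deg P=m$, $p>2m$ and $n$ is large. Mili\'cevi\'c and Ran\dj elovi\'c \cite{MR} improved this to a power saving $O_m(p^{-\varepsilon_mn})$ over $\mF_p$, for $p>m$. Over a given field these theorems cover boundedly many degrees. They rest on the bias of multilinear forms attached to $P$, and the differencing in \cite{MR} raises the correlation to a power exponential in $m$. A loss of this size leaves nothing once $m$ exceeds a multiple of $\log n$.

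For a fixed odd $q$ and large $n$, Theorem \ref{main} gives \eqref{meilin} for all $m$ and with any exponent $t_m<1/3$. It also gives \eqref{meilin} uniformly for $m\le n^{1/2-\varepsilon}$, with any exponent less than $2\varepsilon/3$.

Our proof uses neither Vaughan's identity nor differencing. It is closest to the work of Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola \cite{CHLLTV}. They showed that the XOR of $k$ majorities, on disjoint blocks of $\ell$ bits, has correlation at most $(4d/\sqrt\ell)^k$ with every Boolean-valued polynomial of degree $d$. We owe to them the idea that the saving in a dimension count like Smolensky's \cite{Smo} can be made to multiply over blocks. The M\"obius function has no such blocks in the coefficients of $g$. We find blocks among the roots, where they are tied to one another by the Frobenius map.

Here are two more consequences. The first needs no assumption of smoothness or of high rank.

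\begin{corollary}\label{varieties}
Let $q$ be odd and let $n$ be large in terms of $q$. Let $Z\subset A_n$ be the common zero set of polynomials whose degrees sum to at most $n^{1/5}/\log n$. If $Z$ is non-empty, then $|\mE_{g\in Z}\mu(g)|\le\exp(-n^{1/5})$.
\end{corollary}

\begin{corollary}\label{circuits}
Let $q$ be odd and $n\ge2$. Suppose that $\Phi:A_n\to\{0,1\}$ is computed from the bits $1_{g_i=a}$ $(i<n,\ a\in\mF_q)$ by a circuit of depth $d$ with at most $S\ge1$ gates of types $\mathrm{AND}$, $\mathrm{OR}$, $\mathrm{NOT}$, $\mathrm{MOD}_p$, of unbounded fan-in. Then for some $c_{p,d}>0$,
\[
|\mE_{g\in A_n}\mu(g)\Phi(g)|\le4S\exp\big(-c_{p,d}(n/\log n)^{1/(2d+3)}\big).
\]
\end{corollary}

Over the integers, orthogonality of $\mu$ to such circuits of polynomial size is conjectured in \cite{KKV}. Green \cite{Gre} proved it for circuits without $\mathrm{MOD}_p$ gates.

The statement one would most like is a bound $O(q^{-cn})$ for all $q$ and all $m\le cn$. Such a range would be optimal up to the constant: for odd $q$, the function $(-1)^n\mu$ on $A_n$ is the quadratic character of the discriminant, a polynomial of degree at most $2n-2$. We do not reach this. Our range ends just below $\sqrt n$, where that of \cite{CHLLTV} also ends. Our saving is not a power saving, so for fixed $m<p$ the bound of \cite{MR} remains stronger. Our method also fails in characteristic $2$ (Remark \ref{char2}).

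\section{Overview of the paper}

Sections \ref{notations} and \ref{auxiliary} contain definitions and general lemmas. Theorem \ref{main} is proved in Section \ref{proof}, and the applications are derived in Section \ref{applications}.

It suffices to bound the sum of $\mu$ over a union $Z$ of level sets of $P$. Up to a fixed sign, $\mu(g)$ is the sign of the permutation by which Frobenius acts on the roots of $g$. We cut the cycles of this permutation into $M$ long pieces and glue them again in all possible ways. This leads to a signed count of the solutions of the systems
\[
z_i^{Q_i}=z_{\tau(i)}\quad(1\le i\le M),\qquad \tau\in S_M,
\]
where the $Q_i$ are large powers of $q$. As in Stepanov's method \cite{Ste}, we treat $y_i=z_i^{Q_i}$ as a new variable. The indicator of $Z$ then has degree at most $m$ in each $y_i$.

Next we split the indices into $k$ blocks of size $\ell$ and permute only within blocks. In each block, $y$ is a rearrangement of $\ell$ of the $z_i$. Functions on $S_\ell$ are thus polynomials in $y$, with degrees spread over a range of length about $\ell^{3/2}$. Lemma \ref{transversal} shows that multiplication by the sign character moves degrees by this much. The indicator of $Z$ moves them by about $mk\ell$, which is less when $\ell\gg m^2k^2$. Each block should therefore save a constant factor.

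To multiply these savings we use Lemma \ref{index}. It bounds a signed count by the homology of the leading part of an operator whose square is very small. We choose weights so that the equations linking different blocks do not appear in the leading part. The homology is then a tensor product, and we save $e^{-ck}$ (Proposition \ref{key}). Each of the $M=k\ell$ pieces needs length about $\log\ell$. So we need $n\gg m^2k^3\log n$, which explains the exponent $1/3$.

\section{Notations}\label{notations}

We write $[n]=\{1,\dots,n\}$. We let $\Fb$ be an algebraic closure of $\mF_q$ and put $K=\Fb((t))$. Implied constants are absolute.

\begin{definition}[Degree of a set]
A set $Z\subset A_n$ has \emph{degree at most $d$} if its indicator, regarded as an $\mF_q$-valued function on $A_n$, is given by a polynomial over $\mF_q$ of degree at most $d$.
\end{definition}

\begin{definition}[Twisted points and return times]
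For $\sigma\in S_n$ let
\[
X_\sigma=\{z\in\Fb^n: z_i^q=z_{\sigma(i)}\text{ for all }i\},\qquad g_z=\prod_{i=1}^n(x-z_i).
\]
A cycle of length $j$ contributes a copy of $\mF_{q^j}$, so $|X_\sigma|=q^n$. For $I\subset[n]$ and $i\in I$, the \emph{return time} of $i$ to $I$ is the least $j\ge1$ with $\sigma^j(i)\in I$. It does not change when $\sigma$ is replaced by $\pi\sigma$ with $\pi\in\Sym(I)$.
\end{definition}

\begin{definition}[The modules of a block]\label{block}
Let $\xi=(\xi_1,\dots,\xi_\ell)$ and $y=(y_1,\dots,y_\ell)$ be variables. Let $\cB$ be the quotient of $\Fb[\xi,y]$ by the coefficients of
\[
\prod_i(x-y_i)-\prod_i(x-\xi_i).
\]
Let $\cN^+$ and $\cN^-$ be the free $\Fb[\xi]$-modules with bases $1_\sigma$, where $\sigma\in S_\ell$ is even or odd respectively. We let $y_i$ act by $y_i1_\sigma=\xi_{\sigma(i)}1_\sigma$. There are $\Fb[\xi,y]$-linear maps
\[
\iota^\pm:\cB\to\cN^\pm,\qquad \iota^\pm(b)=\sum_{\sgn\sigma=\pm1}b(\xi;\xi_{\sigma(1)},\dots,\xi_{\sigma(\ell)})\,1_\sigma .
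\]
The \emph{Artin monomials} are the $\ell!$ monomials $y^\beta$ with $0\le\beta_i\le\ell-i$. For $e\in\mZ$, let $a(e)$ be the proportion of them with $|\beta|\le e$. Let $\rho^\pm(e)$ be the rank over $\Fb(\xi)$ of the vectors $\iota^\pm(y^\beta)$, where $y^\beta$ runs over the Artin monomials with $|\beta|\le e$.
\end{definition}

\begin{definition}[Weighted spaces]
A \emph{weighted space} is a $K$-vector space $V$ with a basis, each member $u$ of which has a parity and a weight $\wt(u)\in\mZ$. We put
\[
\wt\Big(\sum_uc_uu\Big)=\max_u\big(\wt(u)-\ord_tc_u\big).
\]
The parities give a decomposition $V=V^+\oplus V^-$. An operator is \emph{even} if it preserves the two summands and \emph{odd} if it maps each into the other. For a subspace $U=U^+\oplus U^-$ with $U^\pm\subset V^\pm$, put $\sdim U=\dim U^+-\dim U^-$.

An operator $D$ has \emph{order at most $R$} if $\wt(Dv)\le\wt(v)+R$ for all $v$. It is enough to check this on the basis. Multiplication by $t$ has order $-1$.

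If $\dim V<\infty$, let $V_0$ be the free $\Fb[[t]]$-module on the vectors $t^{\wt(u)}u$. An operator $D$ of order at most $0$ preserves $V_0$, and its \emph{leading part} $\overline D$ is the induced operator on $V_0/tV_0$. Concretely, if $Du$ is a sum of terms $ct^ju'$ with $c\in\Fb$, then the matrix of $\overline D$ retains those coefficients $c$ for which $\wt(u')-j=\wt(u)$.
\end{definition}

\section{Auxiliary results}\label{auxiliary}

The first lemma is a standard description of $\mu$; see for example \cite{Saw}.

\begin{lemma}\label{twist}
For every $\Phi:A_n\to\mC$,
\[
\mE_{g\in A_n}\mu(g)\Phi(g)=(-1)^n\,\mE_{\sigma\in S_n}\sgn(\sigma)\,\mE_{z\in X_\sigma}\Phi(g_z).
\]
\end{lemma}

\begin{proof}
A point $z$ lies in some $X_\sigma$ exactly when $g_z\in A_n$. If $z_i=z_j$ with $i\ne j$, the permutations $\sigma$ with $z\in X_\sigma$ cancel in pairs $\{\sigma,(i\,j)\sigma\}$. Otherwise $\sigma$ is unique, its cycles correspond to the irreducible factors of $g_z$, and $\sgn\sigma=(-1)^n\mu(g_z)$. Each square-free $g$ arises from $n!$ points $z$.
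\end{proof}

\begin{lemma}[Long return times]\label{returns}
Let $M,r\ge1$ and $n\ge34Mr$. Apart from a subset of density at most $4^{-M}$, the group $S_n$ is a disjoint union of cosets $\Sym(I)\sigma$ such that $|I|=M$ and all return times to $I$ are at least $r$.
\end{lemma}

\begin{proof}
Let $J=[2M]$. Call $i\in J$ \emph{short} if its return time to $J$ is less than $r$. If at least $M$ indices in $J$ are not short, let $I(\sigma)$ consist of the first $M$ of them. Return times to $I(\sigma)$ are at least those to $J$. Also $I(\pi\sigma)=I(\sigma)$ for $\pi\in\Sym(J)$. So the set on which $I(\sigma)$ is defined is a disjoint union of cosets of the required kind.

Choose $\sigma$ at random. For $i=1,\dots,2M$ in turn, reveal $\sigma(i),\sigma^2(i),\dots$, stopping after $r-1$ steps or on reaching $J$. No value of $\sigma$ is requested twice, and fewer than $2Mr$ values are revealed. So each step lands in $J$ with conditional probability at most $2M/(n-2Mr)\le1/(16r)$. Hence each $i$ is short with conditional probability at most $1/16$. The probability that $M$ or more indices are short is at most $\binom{2M}{M}16^{-M}\le4^{-M}$.
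\end{proof}

The ring $\Fb[y]$ is free over the symmetric polynomials, with the Artin monomials as a basis \cite[II.G]{Art}. Since the relations defining $\cB$ are homogeneous, base change gives the following.

\begin{lemma}[Artin]\label{artin}
The Artin monomials form a basis of $\cB$ over $\Fb[\xi]$. In $\cB$, a monomial in $y$ of degree $d$ is an $\Fb$-linear combination of terms $\xi^\alpha y^\beta$, with $y^\beta$ an Artin monomial and $|\alpha|+|\beta|=d$.
\end{lemma}

The next lemma takes the place of the rank argument of \cite{CHLLTV}. Its proof is modelled on the index of an odd operator compressed by an idempotent, as in \cite[IV.1]{Con}.

\begin{lemma}[Index bound]\label{index}
Let $V$ be a finite-dimensional weighted space and let $R\ge0$ be an integer. Let $D$ be an odd operator of order at most $0$ such that $D^2$ has order at most $-2R-2$. Let $E$ be an even idempotent of order at most $R$ which commutes with $D$. Then
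\[
|\sdim EV|\le\dim V-2\rk\overline D.
\]
\end{lemma}

\begin{proof}
Let $\rho=\rk\overline D$. Choose $v_1,\dots,v_\rho\in V_0$, each even or odd, such that the $Dv_i$ are independent modulo $tV_0$. Since $\overline D^2=0$, the $2\rho$ vectors $v_i,Dv_i$ are independent modulo $tV_0$. Extend them to an $\Fb[[t]]$-basis of $V_0$ consisting of even and odd vectors.

Define $H$ by $H(Dv_i)=v_i$, and $H=0$ on the other members of this basis. Then $H$ is odd and has order at most $0$. The operator $DH+HD$ sends $v_i$ to $v_i$, and sends $Dv_i$ to $Dv_i+HD^2v_i$. Therefore
\[
DH+HD=1+S+T,
\]
where $S$ has order at most $-2R-2$ and $T$ vanishes on all $v_i$ and $Dv_i$. In particular $\rk T\le\dim V-2\rho$.

Consider the odd operator $X=D+t^{2R+1}EH$ on $EV$. Since $DE=ED$, on $EV$ we have
\[
t^{-2R-1}X^2=1+\big(ES+t^{-2R-1}D^2+t^{2R+1}EHEH\big)+ET.
\]
Each term in the bracket has order at most $-1$. So if $v\in EV$ satisfies $Xv=Tv=0$, then $\wt(v)\le\wt(v)-1$, which forces $v=0$. Hence $\dim\ker X\le\rk T$. As $X$ maps each of $EV^+$ and $EV^-$ into the other, their dimensions differ by at most $\dim\ker X$.
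\end{proof}

We also need the K\"unneth formula. Given odd operators $D_j$ on spaces $V_j=V_j^+\oplus V_j^-$, their \emph{signed sum} on $V=V_1\otimes\dots\otimes V_k$ is
\[
D(v_1\otimes\dots\otimes v_k)=\sum_j(-1)^{|v_1|+\dots+|v_{j-1}|}\,v_1\otimes\dots\otimes D_jv_j\otimes\dots\otimes v_k,
\]
where $|v|$ denotes parity. The $k$ terms anticommute, so $D^2=\sum_jD_j^2$.

\begin{lemma}[K\"unneth]\label{kunneth}
If the $V_j$ are finite-dimensional and $D_j^2=0$ for all $j$, then the homology of $D$ is the tensor product of the homologies of the $D_j$. In particular
\[
\dim V-2\rk D=\prod_j(\dim V_j-2\rk D_j).
\]
\end{lemma}

The last two results are used only for the corollaries.

\begin{theorem}[Warning \cite{War}]\label{warning}
If polynomials on $\mF_q^n$ whose degrees sum to $\Delta$ have a common zero, then they have at least $q^{n-\Delta}$ common zeros.
\end{theorem}

\begin{theorem}[Razborov \cite{Raz}, Smolensky \cite{Smo}]\label{RS}
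Consider a circuit of depth $d$ with at most $S$ gates of types $\mathrm{AND}$, $\mathrm{OR}$, $\mathrm{NOT}$, $\mathrm{MOD}_p$. For every distribution on its inputs and every integer $j\ge1$, there is a Boolean-valued polynomial over $\mF_p$, of degree at most $((p-1)j)^d$, which differs from the circuit with probability at most $S2^{-j}$.
\end{theorem}

\section{M\"obius is orthogonal to polynomials of large degree}\label{proof}

Throughout this section $q$ is odd and $c_0=1/2500$. We begin with a single block, in the notation of Definition \ref{block}.

\begin{lemma}\label{transversal}
Let $\ell=2h$ with $h$ odd, and let $L$ be an integer with $0\le L\le h^{3/2}/22$. There is an integer $e\ge0$ such that
\[
\frac{\rho^+(e)+\rho^-(e)}{\ell!}\ge a(e+L)+c_0 .
\]
\end{lemma}

\begin{proof}
Regard $y_i$ as the function $\sigma\mapsto\xi_{\sigma(i)}$ from $S_\ell$ to $\Fb(\xi)$. Let $W_e$ be the $\Fb(\xi)$-span of the monomials in $y$ of degree at most $e$. By Lemma \ref{artin} it is spanned by the Artin monomials among them. Put $b(e)=(\rho^+(e)+\rho^-(e))/\ell!$. Since $p$ is odd,
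\begin{equation}\label{bdim}
\ell!\,b(e)=\dim\,(1+\sgn)W_e+\dim\,(1-\sgn)W_e=\dim(W_e+\sgn\cdot W_e).
\end{equation}

\emph{Step 1: independent functions.} For $w\in S_\ell$ let $\Des(w)=\{i<\ell:w(i)>w(i+1)\}$, and let $\maj(w)$ be the sum of the elements of $\Des(w)$. We use the descent monomials of Garsia and Stanton \cite{GS}, normalized as
\[
u_w=\prod_{i\in\Des(w)}\frac{y_{w(1)}\cdots y_{w(i)}}{\xi_1\cdots\xi_i}\in W_{\maj(w)}.
\]
Let $\cW$ be the set of $w$ for which fewer than $h/2$ of the $h$ odd numbers $1,3,\dots,\ell-1$ lie in $\Des(w)$. Then $|\cW|=\ell!/2$. We claim that the functions $u_w$ and $\sgn\cdot u_w$, for $w\in\cW$, are linearly independent.

Every value of $u_w$ is a monomial, with non-negative exponents, in the algebraically independent ratios $\xi_{j+1}/\xi_j$. So it suffices to prove independence after setting all these ratios to $0$. Let $S(w)$ be the group of permutations which preserve $[i]$ for each $i\in\Des(w)$. The specialization turns $u_w$ into the indicator $\bar u_w$ of the coset $S(w)w^{-1}$.

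We have $\bar u_w(\sigma)=1$ exactly when $\sigma^{-1}\in wS(w)$. The elements of $wS(w)$ are obtained by rearranging each increasing run of $w$, so $w$ is the lexicographically first of them. Thus the matrix $(\bar u_w(v^{-1}))_{w,v}$ is unitriangular, and the $\bar u_w$ are independent.

The transpositions $(i\ \,i{+}1)$ with $i$ odd commute, and they act on functions by left translation. Since $p$ is odd, the space of functions is a direct sum of joint eigenspaces $U_J$, where $J$ is the set of odd $i$ with eigenvalue $-1$. If $i\notin\Des(w)$, then $(i\ \,i{+}1)$ lies in $S(w)$ and fixes $\bar u_w$. Multiplication by $\sgn$ replaces $J$ by its complement. So for $w\in\cW$,
\[
\bar u_w\in\bigoplus_{|J|<h/2}U_J,\qquad \sgn\cdot\bar u_w\in\bigoplus_{|J|>h/2}U_J .
\]
This proves the claim. By \eqref{bdim}, for uniformly random $w\in S_\ell$,
\begin{equation}\label{blower}
b(e)\ge\mP(\maj(w)\le e\mid w\in\cW).
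\end{equation}

\emph{Step 2: the mean of $\maj$ on $\cW$.} Let $d_i$ be the indicator of $i\in\Des(w)$. The $d_i$ with $i$ odd are independent fair bits. Let $Y$ be their sum minus $h/2$. Then $\mE Y^2=h/4$ and $\mE Y^4\le3h^2/16$, so H\"older's inequality gives $\mE|Y|\ge\sqrt{h/12}$. Put $\eta=\mE|Y|/h$. By symmetry,
\[
\mE(d_i\mid\cW)=\tfrac12-\eta\qquad(i\text{ odd}).
\]
Now let $i<\ell$ be even. The unordered pairs $\{w(i-1),w(i)\}$ and $\{w(i+1),w(i+2)\}$ are independent of the bits with odd index. The bit $d_{i-1}$ decides which member of the first pair is $w(i)$, and $d_{i+1}$ decides which member of the second is $w(i+1)$. Given the bits with odd index, the probability that $d_i=1$ is therefore $5/6$, $1/2$ or $1/6$, according as $d_{i-1}+d_{i+1}$ is $0$, $1$ or $2$. This equals $\frac56-\frac13(d_{i-1}+d_{i+1})$, so
\[
\mE(d_i\mid\cW)=\tfrac12+\tfrac23\eta\qquad(i\text{ even}).
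\]
The odd $i<\ell$ sum to $h^2$ and the even ones to $h(h-1)$. With $e_0=\ell(\ell-1)/4$ we get
\begin{equation}\label{mean}
\mE(\maj\mid\cW)\le e_0-\frac{\eta h^2}{3}\le e_0-\frac{h^{3/2}}{11}.
\end{equation}

\emph{Step 3: the choice of $e$.} The degree of a random Artin monomial is a sum of independent uniform variables. It has distribution function $a$, mean $e_0$ and variance
\[
v=\sum_{i=1}^{\ell}\frac{i^2-1}{12}=\frac{h(8h^2+6h-5)}{36}\le\frac{10h^3}{36}.
\]
Put $\gamma(e)=b(e)-a(e+L)$. By \eqref{blower} and \eqref{mean},
\[
\sum_{e\in\mZ}\gamma(e)\ge(e_0-L)-\mE(\maj\mid\cW)\ge\frac{h^{3/2}}{22}.
\]
On the other hand $b(e)\le\min(2a(e),1)$. So Chebyshev's inequality gives
\[
\gamma(e)\le b(e)-a(e)\le\min(a(e),1-a(e))\le\frac{v}{(e-e_0)^2}.
\]
Suppose that $\gamma(e)<c_0$ for all $e$. The sum of a non-negative unimodal function over $\mZ$ is at most its maximum plus its integral. Hence
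\[
\sum_e\gamma(e)\le c_0+\int_{-\infty}^\infty\min(c_0,v/s^2)\,ds=c_0+4\sqrt{c_0v}<0.043\,h^{3/2},
\]
a contradiction. So $\gamma(e)\ge c_0$ for some $e$, and $e\ge0$ because $b(e)>0$.
\end{proof}

We now combine $k$ blocks. Given integers $m,k\ge1$, put
\begin{equation}\label{params}
h=(220mk)^2+1,\qquad\ell=2h,\qquad M=k\ell,\qquad Q=q^r,
\end{equation}
where $r$ is the least integer with $q^r\ge5000\ell^2$.

\begin{proposition}\label{key}
Let $r_1,\dots,r_M\ge r$ be integers and put $Q_i=q^{r_i}$. Let $f\in\mF_q[x]$ be monic, and put $n=\deg f+\sum_ir_i$. For $\tau\in S_M$ define
\[
Y_\tau=\{z\in\Fb^M:z_i^{Q_i}=z_{\tau(i)}\text{ for all }i\},\qquad
\Gamma(z)=f\prod_{i=1}^M\prod_{j=0}^{r_i-1}\big(x-z_i^{q^j}\big).
\]
If $Z\subset A_n$ has degree at most $m(q-1)$, then
\[
\big|\mE_{\tau\in S_M}\sgn(\tau)\,\mE_{z\in Y_\tau}1_Z(\Gamma(z))\big|\le(1-c_0)^k.
\]
\end{proposition}

\begin{proof}
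Solving the equations one cycle at a time shows that $|Y_\tau|=\prod_iQ_i$. Split $[M]$ into blocks $I_1,\dots,I_k$ of size $\ell$, and let $\Sigma=\prod_j\Sym(I_j)$. By splitting $S_M$ into cosets of $\Sigma$, it suffices to show for each fixed $\tau$ that
\begin{equation}\label{goal}
\Big|\sum_{\sigma\in\Sigma}\sgn(\sigma)\,\#\{z\in Y_{\tau\sigma}:\Gamma(z)\in Z\}\Big|\le(1-c_0)^k(\ell!)^k\prod_iQ_i .
\end{equation}
Put $L=5mM=10mkh$. By \eqref{params} we have $L\le h^{3/2}/22$. Let $e$ be the integer given by Lemma \ref{transversal}.

\emph{Step 1: the operator $D$.} Take variables $z_1,\dots,z_M$ and $y_1,\dots,y_M$, and write $\xi_i=z_{\tau(i)}$. For each $j$, form the modules of Definition \ref{block} in the variables $\xi_i,y_i$ with $i\in I_j$, and extend scalars to $K$. Let $\cB^+$ and $\cB^-$ be two copies of $\cB$, and write $b^\pm$ for the copies of $b\in\cB$. Set
\[
\cM_j=(\cB^+\oplus\cN^+)\oplus(\cB^-\oplus\cN^-),
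\]
with the first bracket even and the second odd. Define an odd module endomorphism $D_j$ by
\[
D_jb^+=t^{(Q-2)L}\,b^-+\iota^-(b),\qquad D_jb^-=\iota^+(b),\qquad D_j\cN^\pm=0 .
\]
Then $D_j^2b^+=t^{(Q-2)L}\iota^+(b)$, and $D_j^2$ vanishes on the other three summands.

Let $\cM=\cM_1\otimes_K\dots\otimes_K\cM_k$, which is a $K[z,y]$-module. Let $D$ be the signed sum of the $D_j$. It is $K[z,y]$-linear, so it acts on
\[
V=\cM\Big/\sum_{i=1}^M(z_i^{Q_i}-y_i)\cM .
\]

\emph{Step 2: the weights.} Put $\phi(d)=\min(\max(d-e,0),L)$. We give the generators of $\cM_j$ over $K[\xi_i:i\in I_j]$ the weights
\[
\wt(1_\sigma)=0,\qquad\wt\big((y^\beta)^+\big)=|\beta|,\qquad\wt\big((y^\beta)^-\big)=|\beta|+(Q-2)\phi(|\beta|),
\]
where $y^\beta$ is an Artin monomial. The space $\cM$ has a $K$-basis of \emph{monomials} $z^\alpha u$, where $\alpha\in\mZ_{\ge0}^M$ and $u=u_1\otimes\dots\otimes u_k$ is a product of generators. Define
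\[
\wt(z^\alpha u)=\sum_i\omega_i(\alpha_i)+\sum_j\wt(u_j),\qquad
\omega_i(s)=(s\bmod Q)+Q\lfloor s/Q_i\rfloor,
\]
with $0\le(s\bmod Q)<Q$. Since $Q$ divides $Q_i$, we have
\begin{gather}
\omega_i(s+1)\le\omega_i(s)+1,\qquad\omega_i(s+Q_i)=\omega_i(s)+Q,\label{om1}\\
\omega_i(s+s')\le\omega_i(s)+(m+1)Q\qquad(0\le s'\le mQ_i).\label{om2}
\end{gather}

The function $\phi$ is non-decreasing and satisfies $\phi(d+1)\le\phi(d)+1$. So by Lemma \ref{artin} and \eqref{om1}, each $y_i$ has order at most $1+(Q-2)=Q-1$ on $\cM$. The entries of $\iota^\pm(y^\beta)$ are monomials of degree $|\beta|$ in $\xi$, and $0\le\phi\le L$. So on $\cM$,
\begin{equation}\label{orders}
D\text{ has order at most }0,\qquad D^2=\sum_jD_j^2\text{ has order at most }-(Q-2)L .
\end{equation}

Call $z^\alpha u$ \emph{reduced} if $\alpha_i<Q_i$ for all $i$. Multiplication by $z_i^{Q_i}$ raises weights by exactly $Q$, and $y_i$ raises them by less. Hence for reduced $z^\alpha u$ and $\nu\in\mZ_{\ge0}^M$,
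\[
\prod_i(z_i^{Q_i}-y_i)^{\nu_i}\,z^\alpha u=\prod_iz_i^{Q_i\nu_i}\,z^\alpha u+(\text{monomials of smaller weight}).
\]
The weights of monomials are non-negative integers, so by induction on the weight the elements on the left form a basis of $\cM$. Those with $\nu\ne0$ span the kernel of $\cM\to V$. We conclude:
\begin{equation}\label{reduce}
\parbox{0.84\textwidth}{the reduced monomials form a basis of $V$, and every other monomial is equal in $V$ to an $\Fb$-linear combination of reduced monomials of strictly smaller weight.}
\end{equation}
This makes $V$ a finite-dimensional weighted space. The bounds \eqref{orders} remain true on $V$.

\emph{Step 3: the idempotent $E$.} On $\cM$, corresponding coefficients of $\prod_i(x-y_i)$ and $\prod_i(x-z_i)$ act in the same way. So on $V$ we have $\prod_i(x-z_i^{Q_i})=\prod_i(x-z_i)$. Raising the coefficients of $\Gamma(z)$ to the power $q$ replaces the factor $\prod_i(x-z_i)$ by $\prod_i(x-z_i^{Q_i})$ and changes nothing else. Hence each coefficient $\Gamma_s$ of $\Gamma(z)$ satisfies $\Gamma_s^q=\Gamma_s$ on $V$.

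Let $\Pi$ be a polynomial over $\mF_q$ of degree at most $m(q-1)$ which represents $1_Z$. Let $E$ be multiplication by $\Pi(\Gamma(z))$ on $V$. The polynomial $\Pi^2-\Pi$ lies in the ideal generated by the $g_s^q-g_s$, so $E$ is idempotent. It is even and commutes with $D$.

Each $\Gamma_s$ has degree at most $(Q_i-1)/(q-1)$ in $z_i$. Thus $\Pi(\Gamma(z))$ has degree at most $mQ_i$ in $z_i$. By \eqref{om2} and \eqref{reduce}, $E$ has order at most $R=2mQM$. Moreover
\[
(Q-2)L-2R=mM(Q-10)\ge2 .
\]
So Lemma \ref{index} applies, and
\begin{equation}\label{applied}
|\sdim EV|\le\dim V-2\rk\overline D .
\end{equation}

To compute the left side, split $V$ into $4^k$ submodules by choosing one of $\cB^\pm,\cN^\pm$ in each block. Suppose that a copy of $\cB$ is chosen somewhere. Exchanging $\cB^+$ and $\cB^-$ in the first such block gives an isomorphic submodule of the opposite parity. So these submodules cancel in $\sdim EV$. What remains is
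\[
\bigoplus_{\sigma\in\Sigma}K[z]\big/\big(z_i^{Q_i}-z_{\tau\sigma(i)}:i\in[M]\big),
\]
where the summand indexed by $\sigma$ has the parity of $\sigma$. This summand has dimension $\prod_iQ_i=|Y_{\tau\sigma}|$, so it is the algebra of $K$-valued functions on $Y_{\tau\sigma}$. On it, $E$ is multiplication by $1_Z\circ\Gamma$. Therefore $|\sdim EV|$ is the left side of \eqref{goal}.

\emph{Step 4: the leading part.} By \eqref{reduce}, terms which are not reduced make no contribution to $\overline D$. Hence $\overline D$ is the signed sum of operators $\overline D_j$ on spaces $\overline V_j$, described as follows. The $\Fb$-space $\overline V_j$ has as basis the reduced monomials of $\cM_j$, so
\[
\dim\overline V_j=3\,\ell!\,B_j,\qquad B_j=\prod_{i\in I_j}Q_{\tau(i)} .
\]
The operator $\overline D_j$ retains those terms of $D_j$ which are reduced and have the same weight as the input.

The $\cB^-$-component of $\overline D_j(\xi^\alpha y^\beta)^+$ is $(\xi^\alpha y^\beta)^-$ if $|\beta|\ge e+L$, and is zero otherwise. Also $\overline D_j(\xi^\alpha y^\beta)^-=0$ if $|\beta|>e$. In particular $\overline D_j^2=0$.

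Call a reduced exponent $\alpha$ \emph{good} if $(\alpha_i\bmod Q)\le Q-\ell$ for all $i\in I_j$. The proportion of good exponents is at least $1-\ell^2/Q\ge1-c_0/2$. The exponents in an Artin monomial are less than $\ell$. So if $\alpha$ is good and $|\beta|\le e$, all terms of $\xi^\alpha\iota^\pm(y^\beta)$ are retained, and
\[
\overline D_j(\xi^\alpha y^\beta)^-=\xi^\alpha\iota^+(y^\beta),\qquad
\overline D_j(\xi^\alpha y^\beta)^+=\xi^\alpha\iota^-(y^\beta).
\]
If vectors are independent over $\Fb(\xi)$, then their multiples by the monomials $\xi^\alpha$ are independent over $\Fb$. So the image of $\overline D_j$ meets the span of the monomials from $\cN^+\oplus\cN^-$ in dimension at least
\[
(1-c_0/2)\big(\rho^+(e)+\rho^-(e)\big)B_j .
\]
The projection of the image to the $\cB^-$-component has dimension at least $(1-a(e+L))\,\ell!\,B_j$. Add these two bounds, and use Lemma \ref{transversal} together with $\rho^+(e)+\rho^-(e)\le\ell!$. This gives
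\[
\rk\overline D_j\ge(1+c_0/2)\,\ell!\,B_j,\qquad\text{so}\qquad
\dim\overline V_j-2\rk\overline D_j\le(1-c_0)\,\ell!\,B_j .
\]
By Lemma \ref{kunneth}, the right side of \eqref{applied} is at most $(1-c_0)^k(\ell!)^k\prod_iQ_i$. This proves \eqref{goal}.
\end{proof}

\begin{theorem}\label{sets}
There is an absolute constant $c>0$ such that the following holds. If $q$ is odd, $n\ge2$, $m\ge1$ and $Z\subset A_n$ has degree at most $m(q-1)$, then
\[
|\mE_{g\in A_n}\mu(g)1_Z(g)|\le3\exp\Big(-c\Big(\frac n{m^2\log n}\Big)^{1/3}\Big).
\]
\end{theorem}

\begin{proof}
Let $k=\lfloor c_1(n/(m^2\log n))^{1/3}\rfloor$, where $c_1>0$ is a small absolute constant. It is enough to prove the bound $2\exp(-c_0k)$, so we may assume $k\ge1$. Choose the parameters as in \eqref{params}. Then $\ell\le M\le10^5m^2k^3\le10^5c_1^3n/\log n$. For small $c_1$ this gives $\ell\le n$, hence $r=O(\log n)$, and then $34Mr\le n$.

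Apply Lemma \ref{twist} with $\Phi=1_Z$, and split $S_n$ as in Lemma \ref{returns}. Consider one coset $\Sym(I)\sigma$. Let $r_i\ge r$ be the return time of $i\in I$, and define $\sigma_I\in\Sym(I)$ by $\sigma_I(i)=\sigma^{r_i}(i)$. For $\pi\in\Sym(I)$, the equations of $X_{\pi\sigma}$ are
\[
z_{\sigma^j(i)}=z_i^{q^j}\quad(i\in I,\ 0<j<r_i),\qquad z_i^{q^{r_i}}=z_{\pi\sigma_I(i)}\quad(i\in I),
\]
together with the equations on the cycles of $\sigma$ that avoid $I$. The latter do not depend on $\pi$. Fix a solution of them. Its coordinates are the roots of a monic $f\in\mF_q[x]$.

Identify $I$ with $[M]$. The remaining coordinates are then parametrized by $Y_\tau$ with $\tau=\pi\sigma_I$, and $g_z$ is the polynomial $\Gamma$ of Proposition \ref{key}. As $\pi$ varies, $\tau$ runs over $S_M$ and $\sgn(\pi\sigma)\sgn(\tau)$ is constant. So the average over the coset is at most $(1-c_0)^k$ in absolute value. Including the exceptional permutations, the total is at most $(1-c_0)^k+4^{-M}\le2\exp(-c_0k)$.
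\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first treat $A_n$. For $S\subset\mF_q$, the set $P^{-1}(S)$ has indicator $\sum_{a\in S}(1-(P-a)^{q-1})$, so it has degree at most $m(q-1)$. The numbers $\theta_a=\mE_{g\in A_n}\mu(g)1_{P(g)=a}$ are real. Apply Theorem \ref{sets} to $P^{-1}(S)$ for $S=\{a:\theta_a>0\}$ and for $S=\{a:\theta_a<0\}$. We obtain
\[
|\mE_{g\in A_n}\mu(g)F(P(g))|\le\sum_a|\theta_a|\le6\exp\Big(-c\Big(\frac n{m^2\log n}\Big)^{1/3}\Big).
\]

For $G_n$ we may assume $n\ge4$. The non-zero elements of $G_n$ are partitioned into the sets $aA_j$, with $a\in\mF_q^*$ and $j<n$. We have $\mu(ag)=\mu(g)$, and $g\mapsto P(ag)$ has degree at most $m$ on $A_j$. For $j\ge n/2$ we use the bound just proved. The remaining elements form a proportion at most $3^{-(n-1)/2}$ of $G_n$. The theorem follows after adjusting $c$ and $C$.
\end{proof}

\begin{remark}\label{char2}
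We used that $p$ is odd only in Lemma \ref{transversal}, and that lemma is false for $p=2$ and large $\ell$. By Lagrange interpolation, $1_{\sigma(i)=j}$ has degree at most $\ell-1$ in $y_i$. So the number of inversions of $\sigma$, reduced modulo $p$, has degree at most $2\ell-2$ in $y$. For $p=2$ this function is the indicator of the odd permutations. It follows that $\rho^+(e)+\rho^-(e)\le\ell!\,a(e+2\ell-2)$ for every $e$.
\end{remark}

\section{Polynomial equations in primes and other applications}\label{applications}

\begin{proof}[Proof of Theorem \ref{primes}]
The identity $\Lambda(g)=-\sum_{u\mid g}\mu(u)\deg u$, with $u$ monic, gives
\[
\mE_{g\in A_n}(\Lambda(g)-\Lambda_N(g))F(P(g))=-\sum_{N<j\le n}j\;\mE_{w\in A_{n-j}}\mE_{u\in A_j}\mu(u)F(P(uw)).
\]
For fixed $w$, the map $u\mapsto P(uw)$ is a polynomial of degree at most $m$ on $A_j$. Applying Theorem \ref{main} to the inner average proves (1).

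For (2), let $\chi$ be a non-trivial additive character. The multiples of a monic $u$ of degree at most $N$ form an affine subspace of $A_n$. So $1_{u\mid g}$ is an average of functions $\chi(l(g))$ with $\deg l\le1$, and hence
\[
|\mE_{g\in A_n}1_{u\mid g}\,\chi(P(g))|\le q^{-2N}.
\]
There are at most $2q^N$ such $u$. Thus $|\mE_{g\in A_n}\Lambda_N(g)\chi(P(g))|\le2Nq^{-N}$, which is $O(\delta)$ since we may take $c\le1$. By (1), $\mE_{g\in A_n}\Lambda(g)\chi(P(g))=O(\delta)$. Now expand $1_{P(g)=a}$ in additive characters. The trivial character gives the main term, because $\sum_{g\in A_n}\Lambda(g)=q^n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{varieties}]
Let $P_1,\dots,P_j$ define $Z$, and put $\Delta=\lfloor n^{1/5}/\log n\rfloor$. For a non-trivial additive character $\chi$, the function $1_Z$ is the average of $\chi(\sum_ia_iP_i)$ over $a\in\mF_q^j$. Each polynomial $\sum_ia_iP_i$ has degree at most $\Delta$. Theorems \ref{main} and \ref{warning} give
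\[
|\mE_{g\in Z}\mu(g)|\le Cq^{\Delta}\exp\big(-cn^{1/5}(\log n)^{1/3}\big).
\]
For large $n$ this is at most $\exp(-n^{1/5})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{circuits}]
Put $J=(n/\log n)^{1/(2d+3)}$, $j=\lceil J\rceil\le2J$ and $m=((p-1)j)^d$. Each input bit $1_{g_i=a}=1-(g_i-a)^{q-1}$ has degree $q-1$. By Theorem \ref{RS}, there is a set $Z$ of degree at most $m(q-1)$ such that $\Phi=1_Z$ outside a proportion $S2^{-j}$ of $A_n$. Since $n/(m^2\log n)\ge J^3(2p)^{-2d}$, Theorem \ref{sets} gives
\[
|\mE_{g\in A_n}\mu(g)\Phi(g)|\le S2^{-J}+3\exp\big(-c(2p)^{-2d/3}J\big).\qedhere
\]
\end{proof}

\end{document}
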